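\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sF}{{\sf F}}
\newcommand{\sw}{{\sf w}}
\newcommand{\sz}{{\sf z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Partial regularity for the Stefan problem with surface tension]
{Partial regularity and convergence of weak solutions of the Stefan problem with surface tension}
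\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-phase Stefan problem with Gibbs--Thomson law is considered in a bounded domain of dimension two or three, for arbitrary initial data and with boundary contact permitted. Every global weak solution in the sense of Luckhaus is shown to be classical outside a closed set of times of measure zero. In the plane this set has vanishing $3/4$-dimensional Hausdorff measure. The interfaces obey $C^{1,\alpha}$-bounds which are uniform across the singular times. Furthermore, no singularities occur after some finite time, and the solution approaches the set of equilibria. If the container is real analytic, it converges to a single equilibrium.
\end{abstract}
\maketitle

\section{Introduction}

Pr\"uss, Simonett and Zacher \cite{PSZ13}, and Pr\"uss, Simonett and Wilke \cite{PSW16}, have proved that solutions of thermodynamically consistent Stefan problems with surface tension are global and approach equilibrium, provided they develop no singularities. This proviso includes a priori bounds in strong norms and a uniform ball condition, which fixes the topology of the interface and keeps it away from the outer boundary. It fails in simple examples. In this paper we describe, for the standard form of the problem, solutions which start from arbitrary data and are continued through their singularities.

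\medskip\noindent
{\bf 1.}\, Let $\Omega\subset\R^n$, $n\in\{2,3\}$, be a bounded domain with smooth boundary. At time $t$ one phase occupies a set $E(t)\subset\Omega$, and $\Gamma(t)=\Omega\cap\partial E(t)$ is the interface. We write $\nu$ for the outer normal, $V$ for the normal velocity, $\cH=-{\rm div}_\Gamma\nu$ for the curvature, and $\jump{\cdot}$ for the outer trace minus the inner trace. The problem reads
\begin{equation}\label{stefan}
\left\{\begin{aligned}
\partial_tu-\Delta u&=0&&\text{in }\Omega\setminus\Gamma(t),\\
\partial_\nu u&=0&&\text{on }\partial\Omega,\\
\jump{u}=0,\quad u+\cH&=0&&\text{on }\Gamma(t),\\
\jump{\partial_\nu u}&=V&&\text{on }\Gamma(t),
\end{aligned}\right.
\end{equation}
with a right angle wherever $\Gamma(t)$ meets $\partial\Omega$. Constant material parameters, common to both phases, have been scaled to one.

This model belongs to the family with affine surface tension mentioned in the introduction of \cite{PSW16}. To see this, let $\theta$ be the absolute temperature. Take surface tension $\theta$, heat capacities and conductivities $\theta^{-2}$, and jump of free energy $\theta/\theta_m-1$. Then $u=1/\theta_m-1/\theta$ solves \eqref{stefan}.

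\medskip\noindent
{\bf 2.}\, There are two theories for \eqref{stefan}. Classical solutions exist for a short time \cite{Rad91,EPS03,PSZ13}, and globally near stable equilibria \cite{Had12,PSZ13}; for boundary contact see \cite{Rau20}. They may break down even under radial symmetry \cite{Mei94}, in which case they have been continued by jumps in \cite{NS22}.

On the other hand, Luckhaus \cite{Luc90} constructed global weak solutions with a sharp interface for arbitrary data. Related constructions are found in \cite{AW00,Rog04,RS06}, and a global attractor is obtained in \cite{RSS11}. The solutions of Luckhaus have a minimality property, so the theory of almost minimal surfaces applies to them at almost every fixed time. This gives no information on how the interface moves. We are not aware of any result showing that these solutions, for general data, are classical on even one time interval, or that they converge as $t\to\infty$.

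Results of this kind exist for neighboring problems. The singular times of the one-phase Stefan problem without surface tension are estimated in \cite{FRS24}. For the Mullins--Sekerka flow, weak-strong uniqueness is proved in \cite{FHLS24}, and convergence in three dimensions under a separation hypothesis in \cite{JMOS24}. Eventual regularity of the volume-preserving mean curvature flow is obtained in \cite{AJJ26}, under a bound on the perimeter.

\medskip\noindent
{\bf 3.}\, We shall connect the two theories. The following holds for every Luckhaus solution, as defined in Section~2, with no assumption of smallness, symmetry or regularity on the data.
\begin{itemize}
\item The solution is classical outside a closed set $\cS$ of times, and the Hausdorff measure of $\cS$ of dimension $(n+1)/4$ is zero (Theorem~\ref{main}).
\item The set $\cS$ is bounded, so the solution is eventually classical (Theorem~\ref{main}).
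\item Away from $t=0$, the interfaces are embedded and uniformly of class $C^{1,\alpha}$ up to $\partial\Omega$ (Theorem~\ref{geometry}).
\item All limit points as $t\to\infty$ are equilibria. The solution converges if $\partial\Omega$ is analytic, or if one limit point has no boundary contact (Theorem~\ref{conv}).
\end{itemize}
The first two statements are the counterpart for \eqref{stefan} of the structure theorem of Leray \cite{Ler34} for the Navier--Stokes equations. In general $\cS$ is not empty, see Remark~\ref{example}.

\medskip\noindent
{\bf 4.}\, The exponent is suggested by scaling. At leading order, a tangential length $r$ corresponds to a normal length $r^2$ and to a time $r^4$. An oscillation of $u$ of order one in such a box dissipates the energy $r^{n+1}=(r^4)^{(n+1)/4}$. Thus the dissipation is critical for $n=3$.

Leray's argument would need local well-posedness and weak-strong uniqueness at this critical regularity. The latter is not to be expected here, as a minimizing interface may jump while the classical solution still exists. Instead we compare the weak solution with itself at an earlier time, by means of a relative energy of the type used in \cite{FHLS24}. This shows that the dissipation $y(t)=\int_\Omega|\nabla u(t)|^2\,dx$ is almost decreasing until a jump occurs; for gradient flows of convex functionals it would be decreasing \cite{Bre73}. The main steps are the critical estimate in Proposition~\ref{key}, and Lemma~\ref{ode}, which prevents the interface from jumping away and quickly returning.

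Smoothness then follows from maximal regularity in a critical $L_2$-setting and from translation invariance, in the spirit of \cite{EPS03}. To flatten the interface we mollify the height function in time, a device borrowed from the theory of the heat equation in rough moving domains, see \cite{HL96}.

We make no claim about uniqueness. Weak solutions without the minimality property, such as those of \cite{Rog04}, are not covered, and neither are the general constitutive laws of \cite{PSZ13,PSW16}.

\medskip

The paper is organized as follows. Weak solutions are introduced in Section~2, and their interfaces are parameterized in Section~3. Section~4 contains the estimates for the dissipation. In Section~5 we prove smoothness on the intervals where these estimates hold. The main results are stated and proved in Section~6.

We write $|\cdot|_q$ for $L_q$-norms, $(\cdot|\cdot)$ for inner products, $H^s$ for Sobolev spaces based on $L_2$, and $|\cdot|_{-1}$ for the norm dual to $H^1(\Omega)$. The mean value over $\Omega$ is $\av{\cdot}$, and $P(E)$ is the perimeter of $E$ in $\Omega$. In symbols like $L_q(L_r)$ the outer space refers to time.

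\section{Energy and Weak Solutions}
\noindent
{\bf(a)}\, Let $\chi(t)$ be the characteristic function of $E(t)$, and put
\[
e=u+\chi,\qquad \sF(t)=P(E(t))+\tfrac12|u(t)|_2^2,\qquad y(t)=|\nabla u(t)|_2^2 .
\]
Smooth solutions of \eqref{stefan} satisfy $\partial_te=\Delta u$ in the sense of distributions, and $\sF'=-y$. An {\em equilibrium} consists of a constant $u_*$ and a set $E_*$ whose interface, possibly empty, satisfies $\cH=-u_*$ and is orthogonal to $\partial\Omega$.

\medskip\noindent
{\bf(b)}\, Let $e_0\in L_2(\Omega)$. A measurable pair $(u,E)$ with $\sF\in L_\infty(\R_+)$ and $y\in L_1(\R_+)$ is called a {\em Luckhaus solution} with initial value $e_0$ if there are $\Lambda\ge0$ and a set $G\subset(0,\infty)$ of full measure such that the following holds for all $s<t$ in $G$.
\begin{itemize}
\item[(L1)] $(e(t)-e_0|\psi)=-\int_0^t(\nabla u(r)|\nabla\psi)\,dr$ for all $\psi\in H^1(\Omega)$.
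\item[(L2)] $\int_{\Omega\cap\partial^*E(t)}{\rm div}_\Gamma\,\xi=\int_{E(t)}{\rm div}(u(t)\xi)\,dx$ for all $\xi\in C^1(\bar\Omega;\R^n)$ tangent to $\partial\Omega$.
\item[(L3)] $P(E(t))\le P(F)-(u(t)|\chi_F-\chi(t))+\Lambda|F\triangle E(t)|$ for all $F\subset\Omega$.
\item[(L4)] $\sF(t)+\int_s^ty(r)\,dr\le\sF(s)$.
\end{itemize}
For $\Lambda=1/2$, condition (L3) says that $E(t)$ minimizes
\begin{equation}\label{min}
F\mapsto P(F)+\tfrac12|e(t)-\chi_F|_2^2 .
\end{equation}
The states $(u,\emptyset)$ and $(u-1,\Omega)$ have the same $e$ and the same $\nabla u$. To remove this ambiguity, we require as part of the definition that at most one of the two {\em trivial} sets $\emptyset,\Omega$ occurs among the $E(t)$. Shrinking $G$, we may assume that it consists of Lebesgue points of $y$.

\medskip\noindent
{\bf(c)}\, The following is a form of the compactness lemma of \cite{Luc90}.

\begin{lemma}\label{comp}
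Let $f=g-\phi$ be integer valued, where $g\in L_2(\Omega)$ and $\phi\in H^1(\Omega)$. Then $|f-\av f|_1\le C(1+|\nabla\phi|_2)|g|_2$.
\end{lemma}
\begin{proof}
Let $\Psi(0)=0$ and $\Psi'=4\,{\rm dist}(\cdot,\mathbb Z)$, so that $\Psi$ fixes the integers. Then $|\Psi(\phi)+f|\le2|g|$ and $|\nabla\Psi(\phi)|\le4|g||\nabla\phi|$. Apply the Poincar\'e inequality in $L_1$ to $\Psi(\phi)$.
\end{proof}

\noindent
{\bf(d)}\, Existence is due to Luckhaus \cite{Luc90}, see also \cite{RS06}. We recall the argument, because we need the Neumann condition and the sharp constant in (L4).

\begin{proposition}
For each $e_0\in L_2(\Omega)$ there is a Luckhaus solution with $\Lambda=1/2$.
\end{proposition}
\begin{proof}
Let $K=(1-\ve\Delta)^{-1}$, with Neumann conditions, and start from $u_0=e_0$, $E_0=\emptyset$. Let $E_k$ minimize $P(F)+\frac12(K(e_{k-1}-\chi_F)|e_{k-1}-\chi_F)$. Put $u_k=K(e_{k-1}-\chi_k)$ and $e_k=u_k+\chi_k$, so that $e_k-e_{k-1}=\ve\Delta u_k$. With $f=\chi_F-\chi_k$, minimality reads
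\[
P(E_k)\le P(F)-(u_k|f)+\tfrac12(Kf|f).
\]
Since $K\le1$, this gives (L3). If $F$ is the image of $E_k$ under the flow of $\xi$ at time $r$, then $|f|_{-1}=O(r)$ and $(Kf|f)=O(r^2)$, which gives (L2). The choice $F=E_{k-1}$ yields
\[
\sF_k+\tfrac\ve2|\nabla u_k|_2^2+\tfrac\ve2|\nabla Ku_{k-1}|_2^2\le\sF_{k-1}.
\]
Recall that $BV\cap L_\infty\hookrightarrow H^s$ for $s<1/2$. By the Aubin--Lions lemma, a subsequence of the piecewise constant interpolants $e^\ve$ converges to some $e$ in $L_2(0,T;L_2(\Omega))$ for all $T$, and for a.e.\ $t$. By Lemma~\ref{comp}, applied to $\chi^\ve-\chi^{\ve'}$, we may assume the same for $\chi^\ve-\av{\chi^\ve}$. If the latter limit is nonzero at time $t$, then $E^\ve(t)$ converges to a set $E(t)$. Otherwise all cluster points of $E^\ve(t)$ are trivial, and we put $E(t)=\Omega$ if $\av{e_0}>1/2$, and $E(t)=\emptyset$ if not.

In both cases $E(t)$ minimizes \eqref{min}. Set $u=e-\chi$. As the minimum of \eqref{min} is continuous in $e(t)$, we have $\sF^\ve(t)\to\sF(t)$ a.e. Both gradients in the discrete energy inequality converge weakly to $\nabla u$, and (L1), (L4) follow. Condition (L2) is obvious for trivial $E(t)$. For nontrivial $E(t)$ the perimeters converge, and (L2) follows from Reshetnyak's continuity theorem, along a subsequence for which $u^\ve(t)$ is bounded in $H^1$.
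\end{proof}

\noindent
{\bf(e)}\, From now on $(u,E)$ is an arbitrary Luckhaus solution. We fix $t_*\in(0,1]$ and consider only times $t\ge t_*$. Constants may depend on $t_*$ and on the solution, but not on time. We claim that
\begin{equation}\label{bound}
|e(t)|_{2n}+|e(t)|_{H^{1/3}}\le C .
\end{equation}
Let $S(r)$ be the Neumann heat semigroup. Testing (L1) with eigenfunctions gives
\[
e(t)=S(t_*)e(t-t_*)-\int_0^{t_*}\Delta S(r)\chi(t-r)\,dr .
\]
Since $\chi$ is bounded in $H^{2/5}\cap L_\infty$, the integrand is $O(r^{-29/30})$ in $H^{1/3}$, $O(r^{-4/5})$ in $L_2$, and $O(r^{-1})$ in $L_{4n}$. By interpolation it is integrable in $L_{2n}$, which proves \eqref{bound}. Interpolating once more, we obtain
\begin{equation}\label{e-cont}
|e(t)-e(s)|_2^4\le C|e(t)-e(s)|_{-1}\le C\int_s^t\sqrt{y}\,dr\le C(t-s)^{1/2}.
\end{equation}

\section{Parameterization of the Interface}

By (L3) and \eqref{bound} there is $K_0$ such that all sets $E(t)$, $t\in G$, belong to the class $\cK$ of those $E\subset\Omega$ which satisfy
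\[
P(E)\le P(F)+K_0|E\triangle F|^{1-1/(2n)}\quad\text{for all }F\subset\Omega .
\]
This class is compact in $L_1$. Comparing with $\emptyset$ and $\Omega$ and using the relative isoperimetric inequality, we find $c\le|E|\le|\Omega|-c$ for nontrivial $E\in\cK$. Hence $f=\chi(t)-\chi(s)$ satisfies $|\av f|\le1-c$, and so $|f|_1\le C|f-\av f|_1$. Lemma~\ref{comp} now gives
\begin{equation}\label{close}
|E(t)\triangle E(s)|\le C\big(1+y(s)+y(t)\big)^{1/2}|e(t)-e(s)|_2,\qquad s,t\in G.
\end{equation}

We use the regularity theory of almost minimizers, see \cite{Tam82} for the Euclidean case and \cite{Sim22} for H\"older coefficients. Fix a Lipschitz Riemannian metric on an open subset of $\R^n$, $n\le7$. Consider the sets whose perimeter can be lowered by at most $Cr^{n-1/2}$ through a modification inside a small ball of radius $r$. There is $\alpha\in(0,1/2)$ such that their boundaries are $C^{1,\alpha}$-hypersurfaces. If a sequence of such sets converges in $L_1$, then the boundaries converge locally as graphs, with uniform $C^{1,\alpha}$-bounds. The last assertion combines the small-excess regularity theorem with the continuity of the excess.

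This applies to $\cK$ in the interior of $\Omega$. Near $\partial\Omega$ we reflect, as in \cite{Gru87}. In normal coordinates the evenly reflected Euclidean metric is Lipschitz. The reflected set is almost minimizing for it, as one sees by treating the two halves of a competitor separately. Being $C^1$ and symmetric, its boundary is orthogonal to the mirror. So for $E\in\cK$ the closure $\bar\Gamma$ of the interface is a compact $C^{1,\alpha}$-manifold with boundary $\bar\Gamma\cap\partial\Omega$, and it is orthogonal to $\partial\Omega$.

Let $-\Delta\varrho=1$ in $\Omega$ and $\varrho=0$ on $\partial\Omega$. Choose a polynomial vector field $\zeta$ close to $\nu$ on $\bar\Gamma$. Then
\begin{equation}\label{field}
\xi=(\varrho+|\nabla\varrho|^2)\zeta-(\zeta|\nabla\varrho)\nabla\varrho
\end{equation}
is smooth, tangent to $\partial\Omega$ and transversal to $\bar\Gamma$. The flow time from $\bar\Gamma$ is a $C^1$-function. The zero set $\Sigma$ of a smooth $C^1$-approximation of this function is a smooth cross section. For small $a\in(0,1]$, the flow of $\xi$ defines coordinates $(p,z)\in\Sigma\times[-2a,2a]$ in which $\partial\Omega$ corresponds to $\partial\Sigma\times[-2a,2a]$. We can arrange that $\bar\Gamma\subset\{|z|<a/4\}$.

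Every $F\in\cK$ in a small $L_1$-neighborhood of $E$ agrees with $E$ outside this tube. Inside it, $F=\{z<h(p)\}$ with $|h|\le a/2$ and $|h|_{C^{1,\alpha}}\le C$. We call such a neighborhood, with its coordinates, a {\em chart}. The trivial sets are isolated in $\cK$, and for them we take $\Sigma=\emptyset$. By compactness we have shown the following.

\begin{theorem}\label{geometry}
For each $t_*>0$, the interfaces $\Gamma(t)$ with $t\in G$, $t\ge t_*$, are graphs over finitely many smooth reference manifolds, with uniformly bounded $C^{1,\alpha}$-norms. They are embedded and meet $\partial\Omega$ orthogonally.
\end{theorem}

We fix a finite cover of $\cK$ by charts. Any subset of $\cK$ of small $L_1$-diameter lies in one of them. In a chart we have $dx=J\,dp\,dz$ and $P(F)=\int_\Sigma\cA(p,h,\nabla h)\,dp$. Here $J>0$ and $\cA$ are smooth, and $\cA$ has positive definite Hessian in its third argument. If $h$ represents $E(s)$, $s\in G$, then (L2) yields
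\begin{equation}\label{EL}
\int_\Sigma\big\{\partial_2\cA\,w+(\partial_3\cA|\nabla w)\big\}\,dp=\int_\Sigma(Ju(s))(p,h(p))\,w\,dp,\qquad w\in C^1(\Sigma).
\end{equation}
This is a uniformly elliptic conormal problem. So $\kappa:=1+|\nabla^2h|$ satisfies
\begin{equation}\label{kappa}
|\kappa|_2\le C(1+y(s))^{1/2}.
\end{equation}

Finally we introduce {\em coordinates adapted to $\Gamma(s)$}, replacing $z$ by $z-h(p)$. In these coordinates $\Gamma(s)=\{z=0\}$, and with $D=(D_p,\partial_z)$ we have
\[
dx=J\,dp\,dz,\qquad(\nabla\phi|\nabla\psi)\,dx=(AD\phi|D\psi)\,dp\,dz .
\]
The coefficients $J$ and $A$ are uniformly bounded, positive definite, and Lipschitz in $z$. Let ${\sf e}$ be the unit vector in the direction of $z$. At $z=0$ put $b=J/(A{\sf e}|{\sf e})$, and let $\gamma$ be the $\Sigma$-component of $bA{\sf e}$. Then
\begin{equation}\label{split}
J\partial_z\phi=b\,(AD\phi|{\sf e})-(\gamma|D_p\phi)+O(|z||D\phi|),\qquad|\nabla b|+|\nabla\gamma|\le C\kappa .
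\end{equation}
At $z=0$ the vector $A{\sf e}$ represents a multiple of $\nu$. By the angle condition, $\gamma$ is therefore tangent to $\partial\Sigma$. For $\phi^*(p)=\sup_z|\phi(p,z)|$, integration in $z$ and the embedding $H^1\hookrightarrow L_6$ give
\begin{equation}\label{star}
|\phi^*|_2^2\le C|\phi|_2|\phi|_{H^1},\qquad|\phi^*|_4\le C|\phi|_{H^1}.
\end{equation}

\section{Almost Monotonicity of the Dissipation}

\subsection{The Relative Energy}
Let $s<t$ in $G$ be such that $E(s)$ and $E(t)$ lie in a common chart. We use coordinates adapted to $\Gamma(s)$, write $\Gamma(t)=\{z=w(p)\}$, and set
\begin{gather*}
\tau=t-s,\quad v=u(t)-u(s),\quad f=\chi(t)-\chi(s),\quad\bar u=\frac1\tau\int_s^tu\,dr,\\
m=m(s,t)=\frac1\tau\int_s^ty\,dr,\quad X=|v|_2^2+|w|_{H^1}^2,\quad Z=\int_s^t|\nabla u(r)-\nabla u(s)|_2^2\,dr .
\end{gather*}
Note that $|\nabla\bar u|_2^2\le m$, $|\nabla\bar u-\nabla u(s)|_2^2\le Z/\tau$, and $X\le C$. By (L1),
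\begin{equation}\label{eq}
(v+f|\psi)=-\tau(\nabla\bar u|\nabla\psi),\qquad\psi\in H^1(\Omega).
\end{equation}
We insert $\psi=u(s)$ and use $2\tau(\nabla\bar u|\nabla u(s))=\tau m+\tau y(s)-Z$. Then (L4) becomes
\[
\tfrac\tau2(m-y(s))+\tfrac12Z+\tfrac12|v|_2^2+P(E(t))-P(E(s))-(u(s)|f)\le0 .
\]
Let $\rho=|w-z|$ in the layer between $z=0$ and $z=w(p)$, and $\rho=0$ elsewhere. For either sign of $w$ we have $\int_0^w(\phi(z)-\phi(0))\,dz=\int\rho\,\phi'\,dz$. Taylor expansion of $\cA$ and \eqref{EL} thus lead to
\begin{equation}\label{basic}
\tau(m-y(s))+Z+cX\le C|w|_2^2+2|T|,\qquad T:=\int\rho\,\partial_z(Ju(s))\,dp\,dz .
\end{equation}
We record that $\int\rho\,dz=w^2/2$ and $|\rho|_2^2=|w|_3^3/3$.

The heat equation controls the displacement $w$ in the following way. Let $0<\ell\le a$ and $|\nabla\bar u|_{L_2(|z|<\ell)}\le\beta$. Then
\begin{equation}\label{W}
\int_\Sigma\min\{w^2,\ell^2\}\,dp\le C\Big(\min\{\ell X,\ell^3|v|_{H^1}^2\}+\frac{\tau^2\beta^2}{\ell}+\tau\beta(\ell X)^{1/2}\Big).
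\end{equation}
To prove this, fix a Lipschitz function $\eta$ supported in $[-1,1]$, with $\int\eta=0$, $\eta(0)=1$, and $\eta\ge0$ on $[0,1]$. Put $w_\ell=\min\{w_+,\ell\}$ and test \eqref{eq} with $\psi=w_\ell\,\eta(z/\ell)$. We have
\begin{gather*}
(f|\psi)\ge c|w_\ell|_2^2,\qquad|(v|\psi)|\le C|w_\ell|_2\min\{\ell^{1/2}|v|_2,\ell^{3/2}|v|_{H^1}\},\\
|\nabla\psi|_2\le C\big(\ell^{-1/2}|w_\ell|_2+\ell^{1/2}|\nabla w|_2\big).
\end{gather*}
Young's inequality, and the same argument for $w_-$, give \eqref{W}. In particular,
\begin{equation}\label{W2}
\int_\Sigma\min\{w^2,\ell^2\}\,dp\le C\ell Y\quad\text{if }\;Y\ge X\text{ and }\tau\beta\le\ell Y^{1/2}.
\end{equation}

\subsection{The Critical Estimate}

\begin{proposition}\label{key}
There is $c_0>0$ with the following property. Let $M,\beta>0$ and $\ell_0\in(0,a]$ satisfy
\[
\vartheta(\beta+\beta^{1/2})\le c_0,\qquad\text{where }\vartheta:=\ell_0^{(3-n)/8}.
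\]
Then there are $\tau_0,C_1>0$ such that
\begin{equation}\label{mono}
\tau(m-y(s))+c_0X\le C_1\tau^2
\end{equation}
whenever $\tau\le\tau_0$, the numbers $y(s),y(t),m$ are at most $M$, and the norms of $\nabla u(s)$ and $\nabla\bar u$ in $L_2(|z|<\ell_0)$ are at most $\beta$.
\end{proposition}
\begin{proof}
Constants $C$ are independent of $M,\beta,\ell_0$, while constants $C'$ may depend on them. By \eqref{e-cont} and \eqref{close}, a common chart exists if $\tau_0$ is small. By interpolation with the $C^{1,\alpha}$-bound, $X$ and $|w|_\infty$ are then as small as we please. Set
\[
Y=X+(2\beta\tau/\ell_0)^2,\qquad\ell=\tau\beta Y^{-1/2}+C_0Y^{1/2},
\]
with $C_0\ge1$ to be fixed in (a). For small $\tau_0$ we have $\ell\le\ell_0$ and $|w|_\infty\le\ell_0$.

\medskip\noindent
(a)\, Since $\dim\Sigma\le2$, the Gagliardo--Nirenberg inequality $|w|_k^k\le C|w|_2^2|w|_{H^1}^{k-2}$ holds for $k=3,4,5$. Therefore
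\[
\int_{|w|>\ell}w^2\,dp\le\ell^{-2}|w|_4^4\le CC_0^{-2}|w|_2^2\le\tfrac12|w|_2^2
\]
for a suitable $C_0$. With \eqref{W2} we obtain
\begin{equation}\label{wk}
|w|_2^2\le C\ell Y,\qquad|w|_k^k\le C\vartheta^2\ell Y^{k/2},\quad k=3,4,5 .
\end{equation}
For $n=2$ the factor $\vartheta^2$ comes from $|w|_\infty\le C|w|_2^{1/2}|w|_{H^1}^{1/2}\le C\ell^{1/4}Y^{1/2}$.

Terms of lower order will be bounded by
\[
\cR:=|g|_{4/3}+\big||w|^{1/2}g\big|_2,\qquad g:=\kappa w^2+|w||\nabla w| .
\]
As $w$ is bounded in $C^1$ and $H^1\hookrightarrow L_{18}$, we have $|w|_\infty\le C|w|_{H^1}^{9/10}$. Hence \eqref{kappa} gives $\cR\le C'(|w|_8|w|_{H^1}+|w|_{H^1}^{9/4})$. Moreover $|w|_2^2\le C(\tau\beta Y^{1/2}+Y^{3/2})$ by \eqref{wk}. Interpolating $L_8$ between $L_2$ and $H^1$, we conclude that for every $\ve>0$
\begin{equation}\label{rem}
\cR+|w|_2^2\le\ve X+C'_\ve\tau^2,
\end{equation}
provided $\tau_0$ is small enough. In view of \eqref{basic} and \eqref{rem} it suffices to prove
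\begin{equation}\label{T}
|T|\le C\vartheta(\beta+\beta^{1/2})(Y+Z)+C'\cR .
\end{equation}

\medskip\noindent
(b)\, By \eqref{star}, the part $\int\rho\,u(s)\partial_zJ$ of $T$ is at most $C'\cR$ in modulus. If $Y\ge\tau\beta$, then $\ell\le CY^{1/2}$, and so $|\rho|_2\le C\vartheta Y$ by \eqref{wk}. In this case \eqref{T} follows from the Cauchy--Schwarz inequality. So let $Y<\tau\beta$. Then
\begin{equation}\label{ell}
Y\le\ell Y^{1/2}\le C\tau\beta .
\end{equation}
We may replace $u(s)$ by $\bar u$, because
\[
\Big|\int\rho J\partial_z(u(s)-\bar u)\Big|\le C(Z/\tau)^{1/2}\vartheta(\ell Y^{3/2})^{1/2}\le C\vartheta(\beta ZY)^{1/2}.
\]
Now we insert \eqref{split} into $\int\rho J\partial_z\bar u$. The error term contributes at most $C'|z\rho|_2\le C'\cR$. Since $\gamma$ is tangent to $\partial\Sigma$, integration by parts gives
\[
\Big|\int\rho\,(\gamma|D_p\bar u)\Big|=\Big|\int\bar u\,{\rm div}_\Sigma(\rho\gamma)\Big|\le C\int_\Sigma\bar u^*g\,dp\le C'\cR .
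\]
It remains to estimate $T_0=\int b\rho\,(AD\bar u|{\sf e})$.

\medskip\noindent
(c)\, For this we construct a test function for \eqref{eq}. Let $\psi_1=-{\rm sgn}(w)\,b\rho^2/2$. Off $z=0$ we have $\partial_z\psi_1=b\rho$ and $|D_p\psi_1|_2\le C\cR$. Across $z=0$ the function $\psi_1$ jumps by $-q$, where $q=bw^2/2$. Using the Neumann Laplacian on $\Sigma$, put
\[
\psi_2=(1-z/\ell)_+\exp(-z\sqrt{-\Delta_\Sigma})\,q\quad\text{for }z>0,\qquad\psi_2=0\quad\text{for }z<0 .
\]
Then $\psi=\psi_1+\psi_2$ belongs to $H^1(\Omega)$, and \eqref{eq} yields
\begin{equation}\label{T0}
T_0=-\frac1\tau(v+f|\psi_1+\psi_2)-\int(AD\bar u|D_p\psi_1)-\int_{z>0}(AD\bar u|D\psi_2).
\end{equation}
The middle term is at most $C'\cR$. By \eqref{wk} and \eqref{ell},
\[
\frac1\tau|(v+f|\psi_1)|\le\frac C\tau\big(|v|_2|w|_5^{5/2}+|w|_3^3\big)\le\frac{C\vartheta}\tau\big(\ell^{1/2}Y^{7/4}+\ell Y^{3/2}\big)\le C\vartheta\beta Y .
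\]
Next, the embedding $W^1_{4/3}(\Sigma)\hookrightarrow H^{1/2}(\Sigma)$ and \eqref{wk} imply
\[
N:=\ell^{-1/2}|q|_2+|q|_{H^{1/2}}\le C(\vartheta Y+\cR).
\]
On $z>0$ we have $\ell^{-1}|\psi_2|_2+\ell^{-1/2}|\psi_2^*|_2+|D\psi_2|_2\le CN$. So the terms of \eqref{T0} which contain $\psi_2$ are bounded by
\[
\frac C\tau\big(\ell|v|_2+\ell^{1/2}|w|_2\big)N+C\beta N\le C\Big(\frac{\ell Y^{1/2}}\tau+\beta\Big)N\le C\beta N .
\]
This proves \eqref{T}.
\end{proof}

\subsection{The Planar Case}
For $n=2$ we also need the dependence on $M$.

\begin{lemma}\label{planar}
Let $n=2$. There is $\ve_0>0$ such that, if $M\ge1$, $\tau M^4\le\ve_0$ and $y(s),y(t),m\le M$, then $m\le y(s)+CM(\tau M^4)^{1/9}$.
\end{lemma}
\begin{proof}
By \eqref{e-cont} and \eqref{close} we have $|E(t)\triangle E(s)|\le C(\tau M^4)^{1/8}$, so there is a common chart. We may assume $m\ge y(s)$. From \eqref{basic},
\begin{equation}\label{p1}
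\tau(m-y(s))+X\le CM^{1/2}|w|_3^{3/2}.
\end{equation}
Taking $\ell=\tau^{1/2}$ and $\beta=M^{1/2}$ in \eqref{W}, we get
\[
r:=\tau^{-1}\int_\Sigma\min\{w^2,\tau\}\,dp\le C\big(\tau^{1/2}M+\tau^{1/4}(MX)^{1/2}\big).
\]
The set $\{w^2>\tau\}$ has length at most $r$, which is small. So it contains no component of $\Sigma$, and
\[
|w|_\infty\le\tau^{1/2}+(rX)^{1/2},\qquad|w|_3^3\le Cr\big(\tau^{3/2}+(rX)^{3/2}\big).
\]
Inserting this into \eqref{p1} and using Young's inequality, we find
\begin{align*}
X&\le C\big(M^{1/2}r^{1/2}\tau^{3/4}+M^2r^5\big)\\
&\le C\big(\tau M+M^{3/4}\tau^{7/8}X^{1/4}+M^7\tau^{5/2}+M^{9/2}\tau^{5/4}X^{5/2}\big).
\end{align*}
As $X\le C$, the last term can be absorbed if $\ve_0$ is small. It follows that $X\le C\tau M$, and then $r\le C\tau^{1/2}M$ and $|w|_\infty\le C\tau^{1/2}$.

Now let $Y=X+M\tau^2/a^2$ and $\ell=\tau(M/Y)^{1/2}$. Then $c|w|_\infty\le\ell\le a$, and \eqref{W2} gives $|w|_2^2\le C\tau(MY)^{1/2}$. Since $|w|_3^{3/2}\le C|w|_2^{5/4}Y^{1/8}$, the right side of \eqref{p1} is at most
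\[
CM^{13/16}\tau^{5/8}Y^{7/16}\le Y+CM^{13/9}\tau^{10/9}\le X+C\tau M(\tau M^4)^{1/9}.\qedhere
\]
\end{proof}

\subsection{Strong Intervals}
The preceding estimates say nothing about times at which $y$ is large, and a priori such times might be dense. The next lemma excludes this.

\begin{lemma}\label{ode}
Let $0<M_0<M_1<M_2$, and suppose that $m(s_0,t)\le M_0$ for all $t\in(s_0,s_1]$. Let $\omega\ge0$ satisfy $\int_0^{s_1-s_0}\omega(\tau)\,d\tau/\tau\le M_1-M_0$. Assume that for $s<t$ in $G\cap[s_0,s_1]$
\begin{equation}\label{hyp}
y(s),\,y(t),\,m(s,t)\le M_2\quad\Longrightarrow\quad m(s,t)\le y(s)+\omega(t-s).
\end{equation}
Then $y\le M_1$ on $G\cap(s_0,t_1)$, where $t_1=s_1-(s_1-s_0)M_0/M_2$.
\end{lemma}
\begin{proof}
Call $t\in G\cap(s_0,s_1]$ {\em low} if $y(t)\le M_2$. For such $t$ the function $\mu(s)=m(s,t)$ satisfies $\mu'=(\mu-y)/(t-s)$ a.e. At almost every $s$ with $\mu(s)\le M_2$, either $y(s)>M_2$ and $\mu'(s)<0$, or \eqref{hyp} applies. In both cases $\mu'(s)\le\omega(t-s)/(t-s)$. Since $\mu(s_0)\le M_0$, we get
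\begin{equation}\label{low}
m(s,t)\le M_1\quad\text{for all low $t$ and all }s\in[s_0,t).
\end{equation}
Letting $s\to t$ gives $y(t)\le M_1$.

Suppose $t'\in G\cap(s_0,s_1)$ is not low, and let $\phi(t)=\int_{t'}^t(y-M_1)\,dr$. As $t'$ is a Lebesgue point, $\phi>0$ immediately after $t'$. By \eqref{low}, no $t>t'$ with $\phi(t)>0$ is low. So $\phi$ increases as long as it is positive, and therefore $y>M_2$ a.e.\ on $(t',s_1)$. This implies $M_2(s_1-t')\le M_0(s_1-s_0)$, that is, $t'\ge t_1$.
\end{proof}

We call an open interval $I$ {\em strong} if $y$ is bounded on $G\cap I$ and \eqref{mono} holds, with a fixed $C_1$, for all sufficiently close $s<t$ in $G\cap I$ and every common chart. In this case, by \eqref{close}, the sets $E(t)$ lie locally in time in one chart, with height functions $h(t)$. The integral of $y(s)-m(s,s+\tau)$ with respect to $s$ over a compact subinterval is at most $\tau\sup y$. Hence \eqref{mono} gives $\int X\,ds\le C\tau^2$, which means that locally in $I$
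\begin{equation}\label{strong}
u\in H^1(L_2(\Omega))\cap L_\infty(H^1(\Omega)),\qquad h\in H^1(H^1(\Sigma))\cap L_\infty(C^{1,\alpha}(\Sigma)).
\end{equation}

\begin{proposition}\label{intervals}
{\rm(a)} There is $\beta_0>0$ such that $I$ is strong if $y\le\beta_0^2$ a.e.\ on $I$. For $n=2$ it suffices that $y\in L_\infty(I)$.\\
{\rm(b)} Each $s_0\in G$ is the left end point of a strong interval.
\end{proposition}
\begin{proof}
Choose $\beta_0$ with $\beta_0+\beta_0^{1/2}\le c_0$. Then (a) follows from Proposition~\ref{key}, where for $n=2$ we take $\ell_0$ small.

For (b) let $\ve=\beta_0^2/8$ and $M_j=y(s_0)+(j+1)\ve/3$, $j=0,1,2$. If $s_1$ is close to the Lebesgue point $s_0$, then $m(s_0,t)\le M_0$ on $(s_0,s_1]$. By \eqref{e-cont} and \eqref{close},
\[
|u(r)-u(s_0)|_2\le C\big(1+y(r)+y(s_0)\big)^{1/4}(r-s_0)^{1/16},\qquad r\in G\cap[s_0,s_1].
\]
Consider pairs $s<t$ in $G\cap[s_0,s_1]$ with $y(s),m(s,t)\le M_2$. As $s_1\to s_0$, both $u(s)$ and $\bar u$ tend to $u(s_0)$ in $L_2$, uniformly over such pairs, hence weakly in $H^1$. Their Dirichlet integrals are at most $y(s_0)+\ve$. So for $s_1$ close to $s_0$ their gradients are within $(2\ve)^{1/2}=\beta_0/2$ of $\nabla u(s_0)$ in $L_2$.

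The set $\{|z|<\ell_0\}$ has measure at most $C\ell_0$. We fix $\ell_0$ so small that $\nabla u(s_0)$ has $L_2$-norm at most $\beta_0/2$ on every such set. Proposition~\ref{key} now gives \eqref{mono} for all the above pairs with $y(t)\le M_2$. Thus \eqref{hyp} holds with $\omega(\tau)=C_1\tau$. After decreasing $s_1$ once more, Lemma~\ref{ode} shows that $y\le M_1$ on $G\cap(s_0,t_1)$. Consequently \eqref{mono} holds for all pairs in this set.
\end{proof}

\section{Smoothness on Strong Intervals}

Let $I$ be strong. After a modification on a null set of times, $u$ is continuous in $L_2$ and $h$ is continuous in $C^1$, by \eqref{strong}. We study the solution near a point of the interface in $\Omega\times I$, which we move to the origin. All statements of Subsection~5.1 are local, and neighborhoods are shrunk without mention.

\subsection{Regularity of the Height Function}
We pass to Euclidean coordinates $x=(x',x_n)$, and from now on $h$ denotes the Euclidean height function. Thus $E(t)=\{x_n<h(x',t)\}$, and we may assume that $h$ and $\nabla h$ vanish at the origin. With $U=u(x',h,t)$, the Gibbs--Thomson law reads
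\begin{equation}\label{GT}
U+B(\nabla h):\nabla^2h=0,
\end{equation}
where $B$ is analytic and positive definite, and $B(0)$ is the identity. Since $U\in L_\infty(H^{1/2})$ and $H^{1/2}\hookrightarrow L_4$, elliptic regularity gives $h\in L_\infty(W^2_4)$. Up to a $C^1$-change of variables, $\partial_th$ is the time derivative of the former height function, multiplied by $\xi_n-(\xi'|\nabla h)$. This factor is bounded in $W^1_4$, so still $\partial_th\in L_2(H^1)$.

For a.e.\ $t$ we have $\Delta u=\partial_tu+\partial_th\,\delta(x_n-h)$. The $H^2$-estimate for this transmission problem, whose interface is of class $W^2_4$, shows that $u\in L_2(H^2)$ on either side of $\Gamma$. It also gives $U\in L_2(H^{3/2})$ and
\begin{equation}\label{SC}
\partial_th=(1+|\nabla h|^2)(D^+-D^-),
\end{equation}
where $D^\pm$ are the traces of $\partial_nu$ from above and below. By \eqref{star}, applied on each side,
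\begin{equation}\label{un}
(\partial_nu)^*\in L_4(L_2)\cap L_2(L_4).
\end{equation}

\begin{lemma}\label{height}
We have $h\in H^{5/4}(L_2)\cap H^{3/4}(H^2)\cap L_2(H^{7/2})$. Moreover, $|h(t)-h(s)|_\infty=o(|t-s|^{1/2})$ uniformly as $t-s\to0$.
\end{lemma}
\begin{proof}
(a)\, Let $w=h(t)-h(s)$ and $N(s)=1+|(\partial_nu)^*(s)|_2$, so that $N\in L_4$. Suppose that $|U(t)-U(s)|\le\phi+(\partial_nu)^*(s)|w|$ for some function $\phi$. Subtracting \eqref{GT} at the two times gives
\[
|B(\nabla h(t)):\nabla^2w|\le\phi+(\partial_nu)^*(s)|w|+C|\nabla^2h(s)||\nabla w| .
\]
We apply the interior $H^2$-estimate and absorb the last two terms by means of
\begin{equation}\label{agmon}
|w|_\infty\le C|w|_2^{1/2}|w|_{H^2}^{1/2},\qquad|\nabla w|_4\le C|w|_2^{1/4}|w|_{H^2}^{3/4}.
\end{equation}
The result, with a smaller ball on the left, is
\begin{equation}\label{H2}
|w|_{H^2}\le C\big(|\phi|_2+N(s)^2|w|_2\big).
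\end{equation}

\noindent
(b)\, Every interval of length $\tau$ contains a time $s$ with $N(s)^4\le C/\tau$. Let $|t-s|\le\tau$. By \eqref{SC} and H\"older's inequality, $|w|_2=o(\tau^{3/4})$ uniformly. We may take $\phi=(u(t)-u(s))^*$, and then $|\phi|_2\le C\tau^{1/4}$ by \eqref{star} and \eqref{strong}. So $|w|_{H^2}\le C\tau^{1/4}$, and \eqref{agmon} yields $|w|_\infty=o(\tau^{1/2})$. This proves the second assertion.

\medskip\noindent
(c)\, Let $t=s+\tau$, with $\tau=\ell^2$ small. Put
\begin{align*}
g_\ell(x',r)&=\frac1\ell\int_0^{3\ell}\big(|\partial_n^2u|+|\partial_tu|\big)(x',h(x',r)+z,r)\,dz,\\
G_\tau(s)&=g_\ell(s)+g_\ell(t)+\frac1\tau\int_s^tg_\ell(r)\,dr .
\end{align*}
Hardy's inequality in the variable $\ell$ shows that, for some $\tau_1>0$,
\begin{equation}\label{hardy}
\int_0^{\tau_1}|G_\tau|^2_{L_2(L_2)}\,\tau^{-1/2}\,d\tau<\infty .
\end{equation}
Fix $x'$. By (b), the interval $h(s)+(\ell,2\ell)$ is contained in $h(r)+(0,3\ell)$ for all $r\in[s,t]$. On this interval $u(r)$ differs from $\Pi_r=U(r)+D^+(r)(x_n-h(r))$ by at most $3\tau g_\ell(r)$, and the mean value of $|u(t)-u(s)|$ is at most $\int_s^tg_\ell\,dr$. So the mean value of $|\Pi_t-\Pi_s|$ is at most $C\tau G_\tau(s)$. As $\Pi_t-\Pi_s$ is affine in $x_n$, we infer
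\begin{equation}\label{traces}
\begin{aligned}
|D^+(t)-D^+(s)|&\le C\tau^{1/2}G_\tau(s),\\
|U(t)-U(s)-D^+(s)w|&\le C\tau G_\tau(s).
\end{aligned}
\end{equation}

By \eqref{hardy}, the first inequality means $D^+\in H^{1/4}(L_2)$, and likewise $D^-\in H^{1/4}(L_2)$. Furthermore $D^\pm\in L_2(L_4)$, and $|\nabla w|_4\le C|w|_{H^1}^{1/2}|w|_{H^2}^{1/2}\le C\tau^{3/8}$ by (b). Hence \eqref{SC} gives $h\in H^{5/4}(L_2)$.

The second inequality in \eqref{traces} permits the choice $\phi=C\tau G_\tau(s)$ in \eqref{H2}. Writing $\delta_\tau h=h(\cdot+\tau)-h$, we obtain
\[
|\delta_\tau h|_{L_2(H^2)}\le C\tau|G_\tau|_{L_2(L_2)}+C|N|_4^2\,|\delta_\tau h|_{L_\infty(L_2)} .
\]
The right side is square integrable against $\tau^{-5/2}d\tau$, by \eqref{hardy} and the embedding $H^{5/4}(L_2)\hookrightarrow B^{3/4}_{\infty,2}(L_2)$. Thus $h\in H^{3/4}(H^2)$.

\medskip\noindent
(d)\, Differentiation of \eqref{GT} gives
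\[
B(\nabla h):\nabla^2\partial_ih=-\partial_iU-(B'(\nabla h)\nabla\partial_ih):\nabla^2h .
\]
The last term is bounded in $L_2$, so $|h|_{H^3}\le C(1+|U|_{H^1})$. Its norm in $W^1_{4/3}\hookrightarrow H^{1/2}$ is then at most $C(1+|h|_{H^3})$. An elliptic operator with coefficients in $W^1_4$ gains two derivatives for data in $L_2$ and in $H^1$, hence for data in $H^{1/2}$. Therefore $h\in L_2(H^{7/2})$.
\end{proof}

\subsection{Flattening the Interface}
Let $\HH^s=H^{s/2}(\R;L_2)\cap L_2(\R;H^s)$ be the parabolic Sobolev spaces over $\R^{n-1}$, and let $W=\R^{n-1}\times(-1,1)$, with variables $(x',z)$. We define
\begin{align*}
\EE_1&=H^1(\R;L_2(W))\cap L_2\big(\R;H^1(W)\cap H^2(W\setminus\{z=0\})\big),\\
\EE_2&=\{h\in\HH^{5/2}:\nabla^2h\in\HH^{3/2}\}=H^{5/4}(L_2)\cap H^{3/4}(H^2)\cap L_2(H^{7/2}),\\
\EE&=\EE_1\times\EE_2,\qquad\FF=L_2(\R\times W)\times\HH^{1/2}\times\HH^{3/2}.
\end{align*}
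Note that $\HH^{3/2}\hookrightarrow L_\infty(H^{1/2})$. So $h\in\EE_2$ implies $h\in L_\infty(H^{5/2})$, and also $\nabla h\in\HH^2$. Fix $\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$, and extend $h\in\EE_2$ to $W$ by
\[
\tilde h(x',z,t)=\int\eta(r)\,h(x',t-z^2r)\,dr .
\]

\begin{lemma}\label{ext}
For $h\in\EE_2$ we have $\partial_z\tilde h\to0$ uniformly as $z\to0$, and
\begin{gather}
|\nabla\tilde h|_\infty\le C\big(|\nabla h|_\infty+[h]_{C^{1/2}(L_\infty)}\big)\le C|h|_{\EE_2},\label{E1}\\
\big|(|\partial_t\tilde h|+|\nabla^2\tilde h|)\,\phi\big|_{L_2(\R\times W)}\le C|h|_{\EE_2}\,|\phi^*|_{L_4(L_2)\cap L_2(L_4)}.\label{E2}
\end{gather}
\end{lemma}
\begin{proof}
Let $h=\sum_{j\ge0}h_j$ be a Littlewood--Paley decomposition in time. By \eqref{agmon},
\[
|h_j|_{L_2(L_\infty)}\le c_j2^{-j},\qquad|\nabla h_j|_{L_2(L_4)}\le c_j2^{-7j/8},\qquad\sum c_j^2\le C|h|^2_{\EE_2}.
\]
Bernstein's inequality shows that $h$ lies in the little H\"older space of order $1/2$ with values in $L_\infty$, and that $\nabla h\in C^{3/8}(L_4)$. We have
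\[
\partial_z\tilde h=-\frac2z\int(r\eta)'(r)\big(h(t-z^2r)-h(t)\big)\,dr .
\]
This gives the first assertion and \eqref{E1}. It also shows that
\[
|\nabla_{x'}\nabla\tilde h(z)|_{L_\infty(L_4)}\le C|z|^{-1/4}|h|_{\EE_2},
\]
which is square integrable in $z$. These derivatives are paired with $\phi^*\in L_2(L_4)$.

The remaining derivatives $\partial_t\tilde h$ and $\partial_z^2\tilde h$ are convolutions in time of $\partial_th$ with test functions at scale $z^2$. For $z^2\sim2^{-k}$ their norms in $L_4(L_\infty)$ are therefore at most
\[
C\sum_jc_j2^{j/4}\min\{1,2^{k-j}\}=:2^{k/4}c_k',\qquad\text{where }\sum(c'_k)^2\le C\sum c_j^2 .
\]
This is again square integrable in $z$, and we pair it with $\phi^*\in L_4(L_2)$.
\end{proof}

For $v(x',z,t)=u(x',z+\tilde h,t)$ the problem takes the form $\cN(v,h)=0$, where
\[
\cN(v,h)=\begin{bmatrix}
\partial_tv-{\sf a}(\nabla\tilde h):\nabla^2v-\dfrac{\partial_t\tilde h-{\sf a}(\nabla\tilde h):\nabla^2\tilde h}{1+\partial_z\tilde h}\,\partial_zv\\[3mm]
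\partial_th-(1+|\nabla h|^2)\jump{\partial_zv}\\[1mm]
v|_{z=0}+B(\nabla h):\nabla^2h
\end{bmatrix}.
\]
Here ${\sf a}$ is analytic near $0$, and ${\sf a}(0)$ is the identity.

We claim that $\cN$ is analytic from $\{(v,h)\in\EE:|\nabla\tilde h|_\infty<c_1\}$ into $\FF$, for some $c_1>0$. For the first component this follows from Lemma~\ref{ext} and \eqref{star}. For the other two, let $\mathbb M$ be the space of all $\phi\in L_\infty(H^{3/2})$ with $\int_0^1|\delta_\tau\phi|^2_{L_2(L_4)}\tau^{-5/2}d\tau<\infty$. It contains $\nabla h$, and
\[
|\phi\psi|_{\mathbb M}\le C\big(|\phi|_\infty|\psi|_{\mathbb M}+|\psi|_\infty|\phi|_{\mathbb M}\big).
\]
So power series converge in $\mathbb M$ on elements of small supremum. Since $H^{3/2}$ is an algebra and $\HH^{3/2}\hookrightarrow L_\infty(L_4)$, elements of $\mathbb M$ are multipliers of $\HH^{3/2}$. By interpolation with $L_2$ they are multipliers of $\HH^{1/2}$. The claim now follows from the trace theorem for $\EE_1$.

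The map $\cN$ commutes with translations in $(x',t)$. It is also local, in the sense that its values on
\[
Q_r=\{|x'|<r,\ |t|+z^2<r^2\},\qquad r<1,
\]
depend only on the values of $(v,h)$ on $Q_r$. The same is true for its derivatives.

We return to our solution. Multiply $h$ by a cut-off function at scale $r_0$ in $x'$ and $r_0^2$ in $t$, and call the result $h_0$. By Lemma~\ref{height} we have $h_0\in\EE_2$. By the same lemma and \eqref{E1}, $|\nabla\tilde h_0|_\infty\to0$ as $r_0\to0$. The chain rule, \eqref{un} and \eqref{E2} show that a cut-off $v_0$ of $u(x',z+\tilde h_0,t)$ belongs to $\EE_1$. Thus $\sz=(v_0,h_0)\in\EE$ satisfies $\cN(\sz)=0$ on some $Q_r$.

\subsection{Maximal Regularity and Higher Derivatives}
Consider the model operator
\[
L_0(v,h)=\big((\partial_t+1-\Delta)v,\ (\partial_t+1)h-\jump{\partial_zv},\ v|_{z=0}+\Delta h\big).
\]
For $\sw=(v,h)\in\EE$ with $v=0$ near $|z|=1$ we have
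\begin{equation}\label{MR}
|\sw|_\EE\le C|L_0\sw|_\FF .
\end{equation}
Indeed, after subtracting a solution of the heat equation on $\R^n$ we may assume $L_0\sw=(0,g_2,g_3)$, with $z\in\R$. Let $(\varsigma,k)$ be the Fourier variables of $(t,x')$, and put $\lambda=1+i\varsigma$ and $\varpi=(\lambda+|k|^2)^{1/2}$. Then
\[
\hat v=(|k|^2\hat h+\hat g_3)e^{-\varpi|z|},\qquad(\lambda+2\varpi|k|^2)\hat h=\hat g_2-2\varpi\hat g_3 .
\]
As $\lambda$ and $\varpi$ lie in the same quadrant, $|\lambda+2\varpi|k|^2|\ge c|\varpi|(|\varpi|+|k|^2)$. The weights of $\HH^s$ and $\EE_2$ are $|\varpi|^s$ and $|\varpi|^{3/2}(|\varpi|+|k|^2)$. So \eqref{MR} follows from Plancherel's theorem.

Let $L=\cN'(\sz)$. Given $\ve>0$, we can choose $r_0$ so small that
\begin{equation}\label{pert}
|(L-L_0)\sw|_\FF\le\ve|\sw|_\EE+C|\sw|_2,\qquad\sw\in\EE .
\end{equation}
To see this, suppose first that $\sz$ has compact support and is smooth on each side of $z=0$. The terms of top order in $L-L_0$ have the coefficients ${\sf a}(\nabla\tilde h_0)-{\sf a}(0)$, $|\nabla h_0|^2$ and $B(\nabla h_0)-B(0)$, which are smooth and uniformly small. All other terms are of lower order and are handled by interpolation. In general, approximate $\sz$ in $\EE$ by such functions and use the continuity of $\cN'$.

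\begin{lemma}\label{local}
Let $\ve$ be small, $r'<r''<r$, and let $\zeta\in C_c^\infty(Q_r)$ equal $1$ on $Q_{r''}$. There is a cut-off function $\zeta_0$, equal to $1$ on $Q_{r'}$, such that
\[
|\zeta_0\sw|_\EE\le C\big(|\zeta L\sw|_\FF+|\zeta\sw|_2\big),\qquad\sw\in\EE .
\]
The same holds, uniformly, if $L$ is replaced by an average of operators $\cN'(\sz')$ with $\sz'$ close to $\sz$.
\end{lemma}
\begin{proof}
Choose cut-off functions $0\le\zeta_j\le1$ supported in $Q_{r''}$, with $\zeta_0=1$ on $Q_{r'}$ and $|\zeta_j|_{C^4}\le C16^j$, such that $\zeta_{j+1}=1$ on some $Q_{r_j}\supset{\rm supp}\,\zeta_j$. Put $\sw_j=\zeta_j\sw$. By locality,
\[
L_0\sw_j=\zeta_jL\sw+\zeta_j(L_0-L)\sw_{j+1}+[L_0,\zeta_j]\sw_{j+1}.
\]
Below, $N$, $C_*$ and $\theta>0$ denote universal constants. For $g=(g_1,g_2,g_3)\in\FF$, interpolation gives
\[
|\zeta_jg|_\FF\le C_*|g|_\FF+C2^{Nj}(|g_2|_2+|g_3|_2).
\]
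If $g=(L_0-L)(v,h)$, then
\[
|g_2|_2+|g_3|_2\le C\big(|\jump{\partial_zv}|_2+|h|_{L_2(H^2)}+|\nabla h|_\infty\big)\le C|(v,h)|_\EE^{1-\theta}|(v,h)|_2^\theta .
\]
The commutator involves only $v,\nabla v$ in $L_2$ and $h,\nabla h$ in $\HH^{3/2}$. So its norm in $\FF$ obeys the same bound, with a factor $2^{Nj}$. From \eqref{MR}, \eqref{pert} and Young's inequality we obtain, after enlarging $N$ and $C_*$,
\[
|\sw_j|_\EE\le C_*\ve|\sw_{j+1}|_\EE+C2^{Nj}\big(|\zeta L\sw|_\FF+|\zeta\sw|_2\big).
\]
Since $|\sw_j|_\EE\le C2^{Nj}|\sw|_\EE$, iteration gives the assertion if $C_*\ve2^N<1$. The estimates used are stable under small changes of $\sz$ and under averaging.
\end{proof}

We can now show by induction that all derivatives $\partial^\mu\sz$ with respect to $(x',t)$ belong to $\EE$, locally in $Q_r$. A difference quotient of $\sz$ is bounded in $L_2$. On $Q_{r''}$ it is annihilated by the average of $\cN'$ over the segment joining $\sz$ to its translate, for any $r''<r$ and small increments. Lemma~\ref{local} gives the claim for $|\mu|=1$.

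Suppose the claim holds up to order $k\ge1$, and let $|\mu|=k$. Differentiating $\cN(\sz)=0$, we find that $L\partial^\mu\sz$ is a sum of terms $\cN^{(j)}(\sz)[\partial^{\mu_1}\sz,\dots,\partial^{\mu_j}\sz]$ with $|\mu_i|<k$. So the difference quotients $\sw$ of $\partial^\mu\sz$ are locally bounded in $L_2$, and $L\sw$ is locally bounded in $\FF$. Lemma~\ref{local} gives the claim for order $k+1$.

In particular $h$ is smooth near the origin, and so is $U$, by \eqref{GT}. On either side of the interface, $u$ solves the heat equation in a smooth domain with smooth Dirichlet data. Hence it is smooth up to the interface. Away from $\bar\Gamma(t)$ it is smooth up to $\partial\Omega$, by the Neumann condition. We have proved the following.

\begin{proposition}\label{smooth}
On a strong interval, and away from the contact set $\bar\Gamma(t)\cap\partial\Omega$, the interface is $C^\infty$ in space and time, $u$ is $C^\infty$ up to the boundary of each phase, and \eqref{stefan} holds pointwise.
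\end{proposition}

\section{Singular Times and Asymptotic Behavior}

\subsection{Partial Regularity}
We call $t_0>0$ a {\em regular time} if, after modification on a null set of times, the following holds in a neighborhood of $t_0$:
\begin{itemize}
\item $u\in H^1(L_2(\Omega))\cap L_\infty(H^1(\Omega))$;
\item $\bar\Gamma(t)$ depends continuously on $t$ in $C^1$, and is orthogonal to $\partial\Omega$;
\item the solution is smooth and classical in the sense of Proposition~\ref{smooth}.
\end{itemize}
The remaining times form the {\em singular set} $\cS$, which is closed in $(0,\infty)$. Strong intervals consist of regular times. We can now state the main result.

\begin{theorem}\label{main}
Let $n\in\{2,3\}$, let $\Omega\subset\R^n$ be a bounded smooth domain, and let $(u,E)$ be any Luckhaus solution of \eqref{stefan} with initial value $e_0\in L_2(\Omega)$. Then
\begin{itemize}
\item[(i)] $\cS$ has Lebesgue measure zero;
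\item[(ii)] $\cS$ is bounded, and $|\nabla u(t)|_2\to0$ as $t\to\infty$;
\item[(iii)] if $n=2$, the $3/4$-dimensional Hausdorff measure of $\cS$ is zero.
\end{itemize}
\end{theorem}
\begin{proof}
As $t_*>0$ is arbitrary, it suffices to consider $\cS_*=\cS\cap[2t_*,\infty)$.

By Proposition~\ref{intervals}(b), every point of $G\cap\cS_*$ is the left end point of a component of the set of regular times. So $G\cap\cS_*$ is countable, and (i) follows.

For the other assertions we use the following criterion. Let $I=[t_0-\delta/2,t_0+\delta/2]$, and suppose that \eqref{hyp} holds on $I$ with $M_2=M$. Then
\begin{equation}\label{crit}
\int_0^\delta\omega(\tau)\frac{d\tau}\tau\le\frac M4,\quad\int_Iy\,dr\le\frac{M\delta}{32}\quad\Longrightarrow\quad y\le\frac M2\ \text{ a.e.\ near }t_0 .
\end{equation}
Indeed, let $s_0$ maximize $s\mapsto\int_{t_0-\delta/2}^s(y-M/4)\,dr$ on $I$. Then $s_0\le t_0-3\delta/8$, and $m(s_0,t)\le M/4$ for all $t>s_0$ in $I$. Lemma~\ref{ode} applies with $M_0=M/4$, $M_1=M/2$ and $s_1=t_0+\delta/2$, and here $t_1\ge t_0+\delta/4$.

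To prove (ii), let $0<M\le\beta_0^2$. By Proposition~\ref{key}, condition \eqref{hyp} holds with $\omega(\tau)=C_1\tau$ on all intervals of some fixed length $\delta$, and we may assume $C_1\delta\le M/4$. Since $y\in L_1(\R_+)$, the criterion \eqref{crit} applies to all large $t_0$. These times are regular by Proposition~\ref{intervals}(a). As $M$ is arbitrary, we also get $y(t)\to0$.

Let $n=2$. For small $\delta$ put $M=(\ve/\delta)^{1/4}$, where $\ve\le\ve_0$. By Lemma~\ref{planar}, condition \eqref{hyp} holds with $\int_0^\delta\omega\,d\tau/\tau\le CM\ve^{1/9}$. We fix $\ve$ so that this is at most $M/4$. Then \eqref{crit} and Proposition~\ref{intervals}(a) show that
\[
\int_{t_0-\delta/2}^{t_0+\delta/2}y\,dr\ge c\,\delta^{3/4}\quad\text{for all }t_0\in\cS_*\text{ and all small }\delta .
\]
Take a maximal $\delta$-separated subset of $\cS_*$, with $N_\delta$ elements. Then $N_\delta$ intervals of length $2\delta$ cover $\cS_*$, and $cN_\delta\delta^{3/4}$ is at most the integral of $y$ over the $\delta$-neighborhood of $\cS_*$. This integral tends to zero with $\delta$, because $\cS_*$ is a compact null set. Hence (iii) holds.
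\end{proof}

\subsection{Convergence to Equilibrium}
For large $t$ we use the continuous representative of the solution. Convergence is understood in $H^1(\Omega)$ for $u$, and in $C^1$ for the height function in a chart.

\begin{theorem}\label{conv}
Let the assumptions of Theorem~\ref{main} hold. Every sequence $t_k\to\infty$ has a subsequence along which $(u,E)$ converges to an equilibrium. Suppose in addition that $\partial\Omega$ is real analytic, or that the interface of one such limit does not touch $\partial\Omega$. Then $(u(t),E(t))$ converges to a single equilibrium as $t\to\infty$.
\end{theorem}
\begin{proof}
By Theorems~\ref{geometry} and~\ref{main}, a subsequence converges to some $(u_*,E_*)$ with $u_*$ constant. Passing to the limit in \eqref{EL} shows that this is an equilibrium. Note that $\av{u(t)}=\av{e_0}-|E(t)|/|\Omega|$, so it remains to prove convergence of $E(t)$. If $E_*$ is trivial, it is isolated in $\cK$, and $E(t)=E_*$ for large $t$ by continuity.

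Otherwise take a chart around $E_*$, and let $h_*$ represent $E_*$. Under either hypothesis we may assume that the field \eqref{field} is analytic near $\bar\Gamma_*$, by analytic elliptic regularity for $\varrho$. For the set $E_h$ with height function $h$, define
\[
\cG(h)=P(E_h)+\frac{|\Omega|}2\Big(\av{e_0}-\frac{|E_h|}{|\Omega|}\Big)^2 .
\]
If $E(t)=E_h$ and $t\in G$, then by \eqref{EL}
\begin{equation}\label{G}
\sF(t)=\cG(h)+\tfrac12|u-\av u|_2^2,\qquad\cG'(h)w=\int_\Sigma\big(J(u-\av u)\big)(p,h(p))\,w\,dp .
\end{equation}

We use the \L ojasiewicz--Simon inequality \cite{Sim83} in the form of \cite[Theorem~2]{FM20}. Let $\mathcal X\subset\tilde{\mathcal X}\subset\mathcal X^*$ be continuously embedded Banach spaces, such that the induced bilinear form on $\mathcal X$ is definite. Let $\cG$ be $C^2$ near a critical point $h_*$, with $\cG'$ analytic into $\tilde{\mathcal X}$, and let $\cG''(h_*):\mathcal X\to\tilde{\mathcal X}$ be Fredholm of index zero. Then for some $\theta\in[1/2,1)$ and all $h$ near $h_*$,
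\[
|\cG(h)-\cG(h_*)|^\theta\le C|\cG'(h)|_{\tilde{\mathcal X}} .
\]
We choose $\mathcal X=C^{1,\alpha/2}(\Sigma)$, with the $L_2$-pairing. For $\tilde{\mathcal X}$ we take the functionals $w\mapsto\int_\Sigma\{\phi w+(\Phi|\nabla w)\}\,dp$ with $\phi\in L_4$ and $\Phi\in C^{\alpha/2}$, equipped with the quotient norm. The map $\cG'$ is analytic, because $J$ and $\cA$ are analytic in $(h,\nabla h)$, uniformly and smoothly in $p$. By Schauder theory for the conormal problem, the principal part of $\cG''(h_*)$ plus the identity is an isomorphism, and the remaining terms are compact. So the inequality applies. By interpolation it holds for all sets in an $L_1$-neighborhood $\mathcal U$ of $E_*$ in $\cK$.

Let $R(t)=\int_t^\infty y\,dr$. Since $\sF(t)$ decreases to $\cG(h_*)$, we deduce from (L4), \eqref{G}, \eqref{star} and the Poincar\'e inequality that
\[
R(t)\le\sF(t)-\cG(h_*)\le Cy(t)^{1/(2\theta)}
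\]
for large $t\in G$ with $E(t)\in\mathcal U$. Thus $\sqrt y\le-C(R^{1-\theta})'$ a.e.\ on the set of such times. If $E(\cdot)$ stays in $\mathcal U$ on $[s,t]$, then $\int_s^t\sqrt y\,dr\le CR(s)^{1-\theta}$, and by \eqref{e-cont} and \eqref{close}
\[
|E(t)\triangle E(s)|\le CR(s)^{(1-\theta)/4}.
\]
Choose $s$ large with $E(s)$ close to $E_*$. By continuity $E(\cdot)$ never leaves $\mathcal U$ after time $s$, and the last estimate shows that $E(t)\to E_*$.
\end{proof}

If the limit has no boundary contact, then by Alexandrov's theorem its interface is a finite, possibly empty, union of disjoint spheres of equal radius. These are the equilibria studied in \cite{PSZ13,PSW16}. No nondegeneracy condition is needed in Theorem~\ref{conv}.

\begin{remark}\label{example}
Singular times do occur. Let $\Lambda=1/2$, so that $E(t)$ minimizes $P(F)-\int_F(e(t)-\frac12)\,dx$. Choose a smooth $e_0$ with $\av{e_0}<-\frac12$ and $\int_B(e_0-\frac12)\,dx>P(B)$ for some ball $B\subset\Omega$. For small $t$ neither trivial set is a minimizer. On the other hand, any limit point as $t\to\infty$ has $u_*\le\av{e_0}$, so that $u_*+\chi_{E_*}<\frac12$. Minimality forces $E_*=\emptyset$, and hence $E(t)=\emptyset$ for large $t$. Since $\emptyset$ is isolated in $\cK$, the map $t\mapsto E(t)$ is discontinuous, and $\cS\ne\emptyset$. Whether $\cS$ is always locally finite remains open.
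\end{remark}

\begin{thebibliography}{99}
\bibitem{Luc90} S.~Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. {\em European J. Appl. Math.} 1 (1990), 101--111.
\end{thebibliography}

\end{document}
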